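# Multiplicities of singular Bohr–Sommerfeld fibers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the local Riemann–Roch number of an isolated isotropic singular fiber of a Lagrangian fibration in dimension four. No normal form is assumed. We ask only that the base be a cone near the singular value, which is automatic for real analytic systems. The number is one if the fiber is Bohr–Sommerfeld and the regular fiber is not null-homologous near it, and it is zero otherwise. For a symplectic Calabi–Yau manifold of dimension $2n$ fibered over a polyhedral base, we deduce that the Riemann–Roch number at level $k$ and the number of Bohr–Sommerfeld fibers differ by a polynomial of degree at most $n-4$. In particular they are equal for Calabi–Yau threefolds.

## 1 Introduction

Our aim is to determine how much a singular fiber of a Lagrangian fibration contributes to the Riemann–Roch number when nothing is known about the type of its singularities.

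Without singular fibers, the Riemann–Roch number equals the number of Bohr–Sommerfeld fibers. This is due to J. E. Andersen [A]; see [HKY] for a direct proof and [El] for bases with corners. H. Fujita, M. Furuta and T. Yoshida [FFY] showed that in general it is a sum of local Riemann–Roch numbers, and that a regular Bohr–Sommerfeld fiber contributes one. They raised the problem of counting the singular fibers, and computed examples on surfaces.

For Calabi–Yau manifolds the comparison is A. Tyurin's *numerical quantization problem* [Ty]. It is closely related to a conjecture of M. Gross [G1], who announced a proof for threefolds under additional assumptions on the fibration. For fibrations with singular fibers of prescribed topological types, Gross also expressed $p_1$ in terms of the critical locus [G2].

In this paper we solve the counting problem for conical singular fibers in dimension four (Theorem 3.3). The naive answer, one for each Bohr–Sommerfeld fiber, fails for exactly one class of fibers, and this class is not empty. We then solve Tyurin's problem for polyhedral fibrations of Calabi–Yau threefolds, and of Calabi–Yau fourfolds over $S^4$ (Theorem 2.3 and Corollary 2.4).

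The idea is to view a neighborhood of the singular fiber as a filling of a contact torus bundle, and to compare it with a filling whose index is known. The main points are:

1. Two fillings have local indices differing by the difference of $(\chi+\sigma)/4$.
2. Adding nodal fibers does not change the local index. After adding enough of them, any singular fiber and a regular Bohr–Sommerfeld fiber have the same boundary.
3. One more handle turns this boundary into a rational homology sphere whose reduced Floer homology has rank at most one, by work of J. Baldwin [B].
4. An argument of F. Lin [L] then bounds $b^+$ of every filling.
5. In higher dimensions the class of $\omega^{n-2}$ is carried by the faces of codimension two, so deeper strata do not enter the leading coefficients.

For various families of these torus bundles the fillings were studied by Ohta–Ono [OO], Golla–Lisca [GL] and Li–Mak–Min [LMM], using symplectic caps with special properties. Our argument treats all of them at once.

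Sections 2, 3 and 4 state the result for symplectic manifolds of any dimension, for a single fiber in dimension four, and for fillings. Each statement is reduced to the next, and Section 5 proves the last. Section 6 contains examples and Section 7 describes what remains open. The appendix treats real analytic systems.

## 2 Symplectic formulation

Let $(M,\omega)$ be a closed symplectic manifold of dimension $2n\ge4$. Let $L$ be a Hermitian line bundle with a connection $\nabla$ of curvature $-2\pi\sqrt{-1}\,\omega$. Put
$$RR(M,L^k)=\int_Me^{k\omega}\,Td(M).$$
In a local unitary trivialization we have $\nabla=d-2\pi\sqrt{-1}\lambda$ with $d\lambda=\omega$, and we call $\lambda$ a *potential*. On a Lagrangian torus bundle the periods of $\lambda$ along the fibers are the *action variables*. Torus fibers are always connected, and the dimension of a compact set is its covering dimension.

Let $B$ be a closed triangulated PL $n$-manifold. Write $\Delta$ for its $(n-2)$-skeleton and $U_\sigma$ for the open star of a simplex $\sigma$.

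**Definition 2.1.** A *polyhedral polarization* is a continuous map $\pi:M\to B$ with a continuous section, satisfying the following conditions.

1. Every fiber has dimension at most $n$.
2. Over $B\smallsetminus\Delta$ the map is a smooth Lagrangian torus bundle, and the action variables are affine on each $n$-simplex.
3. For each vertex $v$ there is a potential $\lambda_v$ on $\pi^{-1}(U_v)$ whose periods, as affine functions on each $n$-simplex containing $v$, vanish at $v$.
4. Each $(n-2)$-simplex $\tau$ has an interior point near which there are $n-2$ single-valued action variables that restrict to coordinates on $\tau$ and pull back to smooth functions on $M$.

**Definition 2.2.** The fiber over $b\in B$ is *Bohr–Sommerfeld of level $k$* if $L^k$ has a potential near it whose periods vanish at $b$. We write $BS(k)$ for the number of such fibers.

For a regular fiber this is the usual condition. Condition 3 is a cohomological way of saying that the fibers over the vertices are isotropic and Bohr–Sommerfeld; compare the fixed point property in [KS].

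**Theorem 2.3.** *Suppose that $c_1(M)=0$ in real cohomology and that $M$ has a polyhedral polarization. Then*
$$RR(M,L^k)-BS(k)\qquad(k\ge1)$$
*is a polynomial in $k$ of degree at most $n-4$. It is zero for $n\le3$, and it equals $\int_M Td(M)-\chi(B)$ for $n=4$. Moreover $\int_Mc_2(M)\,\omega^{n-2}\ge0$.*

Kodaira's vanishing theorem gives the following consequence.

**Corollary 2.4.** *Suppose in addition that $M$ is Kähler. Then $\dim H^0(M,L^k)=BS(k)$ for all $k\ge1$ if $n\le3$. The same holds if $n=4$, $M$ has holonomy $SU(4)$ and $B=S^4$.*

**Remark 2.5.** No local model is assumed for any singular fiber. Over the $(n-3)$-skeleton no smoothness is assumed either. Non-smooth fibers do arise in constructions of SYZ fibrations; see [EM].

## 3 Four-dimensional formulation

### 3.1 Conical fibers

We use the affine cones of [GHK]. Let $d=(d_1,\dots,d_r)$, $r\ge3$, be a cyclic sequence of integers. Starting from a basis $u_0,u_1$ of $\mathbb Z^2$, define $u_i$ for all $i\in\mathbb Z$ by
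$$u_{i-1}+d_iu_i+u_{i+1}=0.$$
Define $A\in SL_2(\mathbb Z)$ by $Au_i=u_{i+r}$. Glue the sectors $\mathbb R_{\ge0}u_i+\mathbb R_{\ge0}u_{i+1}$ consecutively, and identify the $i$-th with the $(i+r)$-th by $A$. The result is the *cone* $C=C(d)$.

The complement $C^*$ of the apex is an integral affine surface with linear transition maps. The *charge* of $C$ is
$$q(C)=12-\sum_{i=1}^r(3+d_i).$$
It is unchanged when a ray $u_i+u_{i+1}$ is inserted, so it depends only on $C$. Any cone glued from rational sectors has this form after subdivision. Noether's formula for toric surfaces says that $q(\mathbb R^2)=0$.

**Definition 3.1.** Let $V$ be a symplectic 4-manifold, and let $\pi$ be a proper continuous map from $V$ onto a star-shaped open neighborhood of the apex of $C$. The fiber $F$ over the apex is *conical* if the following hold.

1. $F$ has dimension at most 2.
2. Away from $F$, the map $\pi$ is a Lagrangian torus bundle.
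3. There is a primitive $\lambda$ of $\omega$ on $V$ whose periods are exactly the integral linear functions on $C^*$.

Appendix A shows that isolated isotropic singular fibers of real analytic integrable systems are conical.

Let $T$ be a regular fiber. For a prequantizing bundle $L$ on $V$, the connection $\nabla+2\pi\sqrt{-1}\lambda$ defines a flat line bundle $\alpha$.

**Definition 3.2.** $F$ is *Bohr–Sommerfeld* if $\alpha|_T$ is trivial. It is *exceptional* if $[T]=0$ in $H_2(V;\mathbb Q)$.

For small $V$ no regular fiber is Bohr–Sommerfeld. Hence the local Riemann–Roch number $RR(V,L)$ of [FFY, Theorem 3.3] is defined. We use its additivity and deformation invariance, and the fact that it is one for a regular Bohr–Sommerfeld fiber [FFY, Theorem 6.11].

We also need a relative Todd class. Suppose a symplectic manifold $M$ is a Lagrangian torus bundle outside a closed set $Z$. There $TM$ is the complexification of the vertical tangent bundle, which is flat. So $(c_1^2+c_2)/12$ has a canonical lift
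$$td\in H^4(M,M\smallsetminus Z;\mathbb R).$$
In dimension four, with $Z$ compact, we write $t(M)=\int_Mtd$.

**Theorem 3.3.** *Let $F$ be a conical fiber.*

1. *If $F$ is not exceptional, then $RR(V,L)=1$ when $F$ is Bohr–Sommerfeld and $RR(V,L)=0$ otherwise. Moreover $12\,t(V)=q(C)=\chi(V)\ge0$.*
2. *If $F$ is exceptional, then $RR(V,L)=0$.*

**Corollary 3.4.** *Suppose a closed prequantized symplectic 4-manifold is a Lagrangian torus bundle outside finitely many conical fibers. Then its Riemann–Roch number is the number of non-exceptional Bohr–Sommerfeld fibers. If the regular fiber is nonzero in $H_2(M;\mathbb Q)$, it is the number of all Bohr–Sommerfeld fibers.*

### 3.2 Reduction to dimension four

We return to Section 2. The action variables identify each $n$-simplex with a lattice simplex, compatibly on common faces. In these coordinates the period of $\lambda_v$ along a cycle $\gamma$ in the fiber over $x$ is $\langle\gamma,x-v\rangle$.

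Write $\operatorname{vol}(\sigma)$ for the volume of a simplex with respect to its own lattice. For an $(n-2)$-simplex $\tau$, the sectors $\sigma/\tau$ of the $n$-simplices $\sigma\supset\tau$ form a cone $C_\tau$.

**Lemma 3.5.** *For every simplex $\sigma$, the fundamental group of $\pi^{-1}(U_\sigma)$ is generated by that of a regular fiber. The number $BS(k)$ is the number of $\frac1k$-integral points of $B$.*

*Proof.* By Hurewicz's theorem, $\pi^{-1}(\Delta)$ has dimension at most $2n-2$. A closed set of codimension two is nowhere dense and does not separate a connected manifold [HW]. Applying this in the universal cover, we see that the fundamental group of $\pi^{-1}(U_\sigma)$ is generated by loops in the regular part. These are products of loops in a fiber and loops in the section. The latter are contractible because $U_\sigma$ is.

Let $b=\sum t_iv_i$ be an interior point of $\sigma=[v_0,\dots,v_j]$. The periods of $\lambda_b=\sum t_i\lambda_{v_i}$ vanish at $b$. If $b$ is $\frac1k$-integral, the closed form $k(\lambda_{v_0}-\lambda_b)$ is integral on a regular fiber, hence on $\pi^{-1}(U_\sigma)$. So $k\lambda_b$ is a potential of $L^k$. The converse holds because two potentials differ by an integral closed form. ∎

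**Lemma 3.6.** *$BS(k)$ is a polynomial with constant term $\chi(B)$, and*
$$BS(k)=\operatorname{vol}(B)\,k^n+\frac1{12}\sum_\tau q(C_\tau)\operatorname{vol}(\tau)\,k^{n-2}+(\text{terms of degree}\le n-4).$$

*Proof.* Ehrhart's theorem gives polynomiality, the leading term and the constant term. Since $B$ is a manifold, $\sum_{\sigma\supset\sigma'}(-1)^{\dim\sigma}=(-1)^n$ for every simplex $\sigma'$. Ehrhart reciprocity therefore gives $BS(-k)=(-1)^nBS(k)$. It remains to find the coefficient $c$ of $k^{n-2}$.

The claimed formula is compatible with dilation. It is also compatible with subdivision, since a new $(n-2)$-simplex not contained in $\Delta$ has charge zero. By the Knudsen–Mumford–Waterman theorem [KKMS, Chapter III], we may thus assume that all simplices are unimodular.

Let $f_j$ be the number of $j$-simplices. Then $BS(k)=\sum_jf_j\binom{k-1}j$ and $(n+1)f_n=2f_{n-1}$. Hence
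$$(n-2)!\,c=\frac{(n+1)(3n+2)}{24}f_n-\frac n2f_{n-1}+f_{n-2}=f_{n-2}-\frac{3n-2}{12}f_{n-1}.$$

Let $[w_1,\dots,w_n]$ be an $(n-1)$-simplex, and let $a,a'$ be the two opposite vertices. Then $a+a'=\sum m_jw_j$ with $\sum m_j=2$. In the cone of the face omitting $w_j$, this simplex gives a ray with $d=-m_j$. So it contributes $-(3n-2)$ to $\sum_\tau q(C_\tau)$, and
$$\sum_\tau q(C_\tau)=12f_{n-2}-(3n-2)f_{n-1}.$$
Since $\operatorname{vol}(\tau)=1/(n-2)!$, the formula follows. ∎

**Proof of Theorem 2.3 assuming Theorem 3.3.** For $\sigma=[v_0,\dots,v_j]$, the forms $\theta_i=\lambda_{v_0}-\lambda_{v_i}$ are closed on $\pi^{-1}(U_\sigma)$, with periods $\langle\gamma,v_i-v_0\rangle$. Let $e_1,\dots,e_j$ be a basis of the lattice of $\sigma$. Let $\vartheta_l$ be the linear combination of the $\theta_i$ with periods $\langle\gamma,e_l\rangle$. By Lemma 3.5 these forms are integral, so they define a map $\vartheta:\pi^{-1}(U_\sigma)\to T^j$. We have
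$$\theta_1\cdots\theta_j=\pm j!\operatorname{vol}(\sigma)\,\vartheta_1\cdots\vartheta_j.\tag{1}$$

*Step 1: slices.* Let $\tau$ be an $(n-2)$-simplex. Take the point $b$ and the action variables $I=(I_1,\dots,I_{n-2})$ of Condition 4, on a small ball $U$ around $b$. On the dense regular part, the Hamiltonian flows of the $I_i$ commute, have period one and preserve $\pi$. So they define a $T^{n-2}$-action on $\pi^{-1}(U)$ preserving $\pi$.

Average the forms $\vartheta_l$ over this action. Then $\vartheta_l(X_{I_i})$ is a constant invertible matrix. Hence $(I,\vartheta)$ is a submersion with symplectic fibers. Let $V_\tau$ be a fiber on which $I=I(b)$.

The map $\pi$ sends $V_\tau$ onto a neighborhood of the apex of $C_\tau$, which we shrink to a star-shaped one. Its regular fibers are Lagrangian 2-tori whose cycles are the $\gamma$ annihilating $\tau$. Thus the periods of $\lambda_{v_0}$ are the integral linear functions on $C_\tau$. The central fiber $F$ has dimension at most 2, because $\pi^{-1}(b)$ is locally $F\times\mathbb R^{n-2}$. So $F$ is conical.

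A regular fiber of $V_\tau$ sweeps out, under the torus action, a nonzero multiple of a regular fiber of $M$. The latter is nonzero in $H_n(\pi^{-1}(U);\mathbb Q)$ because it meets the section once. So $F$ is not exceptional.

The normal bundle of $V_\tau$ is trivialized as a complex bundle by the fields $X_{I_i}$, which are parallel on the regular part. Theorem 3.3 gives
$$\int_{V_\tau}td=t(V_\tau)=\frac{q(C_\tau)}{12}\ge0.\tag{2}$$

*Step 2: localization.* Let $\{\rho_v\}$ be a smooth partition of unity on $M$ subordinate to $\{\pi^{-1}(U_v)\}$. Then $\omega$ is cohomologous to
$$\omega'=\omega-d\sum_v\rho_v\lambda_v=-\sum_vd\rho_v\wedge\lambda_v.$$
Near the preimage of a closed simplex, only the $\rho_v$ belonging to its vertices are nonzero. So $\omega'^j$ vanishes near the preimage of the $(j-1)$-skeleton. Near the preimage of a $j$-simplex $\sigma$ it equals
$$j!\,(d\rho_{v_1}\wedge\theta_1)\cdots(d\rho_{v_j}\wedge\theta_j).$$

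We regard germs of closed forms along these compact sets as Čech classes. The class of $j!\,d\rho_{v_1}\cdots d\rho_{v_j}$ in $\check H^j(\pi^{-1}\sigma,\pi^{-1}\partial\sigma)$ is the pullback of the generator of $H^j(\sigma,\partial\sigma)$ by $\sum\rho_vv$. This map of pairs is linearly homotopic to $\pi$.

Take $j=n-2$. We may then replace $j!\,d\rho_{v_1}\cdots d\rho_{v_j}$ by the pullback under $I$ of a form of integral one supported near $I(b)$. Pair with $td\in H^4(M,M\smallsetminus\pi^{-1}\Delta)$ and use (1) and (2):
$$\int_M\frac{c_1^2+c_2}{12}\,\frac{\omega^{n-2}}{(n-2)!}=\sum_\tau\operatorname{vol}(\tau)\int_{V_\tau}td=\frac1{12}\sum_\tau q(C_\tau)\operatorname{vol}(\tau)\ge0.$$
The signs are positive because, in action-angle coordinates, the $\theta_i$ are conjugate to the barycentric coordinates of $\tau$.

For $j=n$ the slices are points, and the same argument gives $\int_M\omega^n/n!=\operatorname{vol}(B)$.

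*Step 3: conclusion.* Since $c_1=0$, only the powers $k^{n-2i}$ occur in $RR(M,L^k)$. Its constant term is $\int_M Td(M)$. Comparison with Lemma 3.6 proves the theorem. ∎

## 4 Contact formulation

Let $\Lambda\subset T^*C^*$ be the lattice of integral covectors, and put $X_C=T^*C^*/\Lambda$. In linear coordinates $x$ with dual angles $\phi$, the form $\lambda_C=x\cdot d\phi$ is well defined, and its Liouville field is radial. The part of $X_C$ over a loop going once around the apex, transverse to the rays, is a contact torus bundle $Y_C$. Its symplectization is $X_C$.

**Definition 4.1.** A *filling of $C$* is a connected Liouville domain $(W,\lambda)$ with contact boundary $Y_C$ such that $\pi_1(Y_C)\to\pi_1(W)$ is onto. We write $m(W)$ for the local Riemann–Roch number of the trivial line bundle with connection $d-2\pi\sqrt{-1}\epsilon\lambda$, for small $\epsilon>0$.

**Lemma 4.2.** *Consider a Lagrangian torus bundle over an annulus around the apex of $C$. Suppose it has a primitive $\lambda$ whose periods are the integral linear functions. Then it can be identified with $X_C$ over this annulus so that $\lambda-\lambda_C$ is exact.*

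*Proof.* The obstructions to a Lagrangian section lie in the second cohomology of the base [D], so an identification exists. The closed form $\lambda-\lambda_C$ has no periods on the fibers, so its class comes from the annulus. Translation by a closed 1-form $\beta$ on the annulus changes $\lambda_C$ by $d(x\cdot\beta)-\beta$. Hence this class can be removed. ∎

**Theorem 4.3.** *Let $W$ be a filling of $C$ and $T$ a torus fiber of its boundary. Then $b^+(W)\le1$, and the following hold.*

1. *If $[T]\neq0$ in $H_2(W;\mathbb Q)$, then $\pi_1(T)\to\pi_1(W)$ is onto, $m(W)=1$, and $12\,t(W)=q(C)=\chi(W)\ge0$.*
2. *If $[T]=0$ in $H_2(W;\mathbb Q)$, then the cokernel of $\pi_1(T)\to\pi_1(W)$ is $\mathbb Z$, and $m(W)=0$.*

We also need a vanishing lemma, proved independently in Section 5.5. For a flat unitary line bundle $\alpha$, let $b^+(W;\alpha)$ be the positive index of the Hermitian intersection form with coefficients in $\alpha$.

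**Lemma 4.4.** *Let $W$ be a compact connected symplectic 4-manifold whose boundary collar is a Lagrangian torus bundle over an annulus. Suppose $\pi_1(\partial W)\to\pi_1(W)$ is onto. If $\alpha$ is non-trivial on the torus fibers, then*
$$2RR(W,\alpha)=b^+(W;\alpha).$$
*In particular $RR(W,\alpha)=0$ when $b^+(W;\alpha)\le1$.*

**Proof of Theorem 3.3 assuming Theorem 4.3 and Lemma 4.4.** Let $W$ be the preimage of a small star-shaped disk. Since $\dim F\le2$, the manifold $W$ is connected and $\pi_1(W\smallsetminus F)\to\pi_1(W)$ is onto, as in Lemma 3.5. By Lemma 4.2, $W$ is a filling of $C$ after $\lambda$ is changed by an exact form. So only the statements on $RR(V,L)$ need proof.

Suppose $\alpha|_T$ is trivial. In case 1 of Theorem 4.3 the bundle $\alpha$ is trivial. In case 2 it is a character of $\mathbb Z$, and can be deformed to the trivial one without changing it on the fibers. In both cases $RR(V,L)=m(W)$.

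Suppose $\alpha|_T$ is non-trivial. For small $W$ we can scale $\lambda$ to zero while keeping the fibers acyclic. We can then move $\alpha$ slightly to a character of finite order.

Let $\widetilde W$ be the associated finite cover. Its boundary is connected. Its collar is fibered over a finite cover of the annulus, with a sublattice of $\Lambda$ as period lattice. By Lemma 4.2 it is a filling of another cone. Hence $b^+(W;\alpha)\le b^+(\widetilde W)\le1$, and Lemma 4.4 gives $RR(V,L)=0$. ∎

## 5 Local index

### 5.1 Comparison of fillings

Every closed contact 3-manifold has a concave symplectic filling [EH], which we call a cap.

**Lemma 5.1.** *For two fillings $W_0$ and $W_1$ of the same cone,*
$$m(W_1)-m(W_0)=t(W_1)-t(W_0)=\tfrac14\bigl((\chi+\sigma)(W_1)-(\chi+\sigma)(W_0)\bigr).$$

*Proof.* Fix a cap $P$. Each expression is the difference of the Todd genera of $W_1\cup P$ and $W_0\cup P$. For the first, apply [FFY, Theorem 3.3] to the trivial line bundle, with the real polarization on the neck. For the second, use Chern–Weil theory. For the third, use $Td=(\chi+\sigma)/4$ and Novikov additivity. ∎

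### 5.2 Adding nodal fibers

The surjectivity condition of Definition 4.1 survives the attachment of a 2-handle, since the attached cobordism is a 2-handle cobordism from both of its ends. Such an attachment is also injective on $H_2$.

**Lemma 5.2.** *Let $W$ be a filling of $C(d)$, and let $d^+$ be obtained by lowering one entry $d_i$ by one. There is a filling $W^+$ of $C(d^+)$, obtained from $W$ by attaching a 2-handle, with*
$$t(W^+)=t(W)+\tfrac1{12},\qquad m(W^+)=m(W).$$

*Proof.* Complete $W$ by the end of $X_C$, and take a point $p$ far out on the ray through $u_i$. Along the part of this ray beyond $p$, reglue the two adjacent sectors using $d_i-1$ in place of $d_i$. The new affine surface has a node at $p$, with the ray as eigenline. Outside a compact set it is $C(d^+)$.

Over it we have an almost toric fibration with one nodal fiber [S], which extends the given fibration near $\partial W$. Let $W^+$ be the part bounded by a large star-shaped loop. It is $W$ with a 2-handle whose core is swept out by the vanishing cycles over the ray.

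The action variable of the vanishing cycle is zero along the ray. So the core has zero area and $\lambda$ has zero period on its boundary. Hence $\lambda$ extends to a primitive on $W^+$. Its periods are still the linear functions on each sector, and $W^+$ is a filling by Lemma 4.2.

Let $N$ be a small fibered neighborhood of the nodal fiber. The number $t(N)$ is the same for all nodal fibers. A K3 surface has Todd genus 2 and an almost toric fibration with 24 nodes, so $t(N)=1/12$.

For small $\epsilon$, all regular fibers in $W^+\smallsetminus W$ are acyclic for $\epsilon\lambda$. Thus $m(W^+)-m(W)$ is the local Riemann–Roch number of $N$. On $N$ write $\lambda=\lambda_N+\beta$, where the periods of $\lambda_N$ vanish at $p$ and $\beta$ is closed. The form $\beta$ has a nonzero period on the fibers, since $p$ is not the apex.

Scaling $\lambda_N$ to zero deforms the connection to a flat one, $\alpha$, which is non-trivial on the fibers. Since $N\simeq S^1\vee S^2$, we have $b^+(N;\alpha)\le1$. So the local number is zero by Lemma 4.4. ∎

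### 5.3 Surgery on the zero section

The zero section of $X_C$ meets $Y_C$ in a Legendrian knot $K$. Let $Y'$ be the result of Legendrian surgery on $K$. Floer homology is taken with $\mathbb Z/2$ coefficients.

**Lemma 5.3.** *If all $d_i\le-3$, then $Y'$ is a rational homology sphere whose reduced monopole Floer homology has total rank at most one.*

*Proof.* In this case $A$ is hyperbolic with positive trace, and all the $u_i$ lie in one open quadrant bounded by eigenlines [H, §2]. The contact framing of $K$ is the vertical direction annihilated by $x$. Since $x$ is never an eigenvector, this framing agrees with the one given by an eigendirection of the fiber monodromy.

Surgery with this framing gives a manifold $Y^0$ with a genus one open book. Its monodromy is the lift of the fiber monodromy with fractional Dehn twist coefficient zero.

Let $a,b$ be the positive Dehn twists along two curves meeting once. A hyperbolic matrix with positive trace is conjugate to a positive word in $a$ and $b^{-1}$ containing both letters. These letters preserve a common quadrant of tangent directions at the puncture, so this word is the lift in question. By [B, Theorem 4.1], $Y^0$ is an L-space.

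The meridian of $K$ is the boundary of a page. So $Y'$ is obtained from $Y^0$ by $\pm1$ surgery on the binding. By [B, Proposition 3.3], in one spin$^c$ structure $HF^+(Y')$ is, up to a shift, that of the same surgery on a trefoil or on the figure-eight knot. In all other spin$^c$ structures it is that of $S^3$.

The manifolds arising from these knots are $\pm\Sigma(2,3,5)$ and $\pm\Sigma(2,3,7)$, with reduced ranks 0 and 1. Heegaard and monopole Floer homology agree [KLT], which proves the lemma. ∎

For Stein fillings the next lemma is contained in Lin's theorem [L, Theorem 1]. We follow his proof, using Taubes's theorems where he uses an embedding into a surface of general type.

**Lemma 5.4.** *Let $Z$ be a Liouville domain with $b_1(Z)=0$ and $b^+(Z)>0$. Suppose its boundary is a rational homology 3-sphere whose reduced Floer homology has total rank at most one. Then $c_1(Z)$ is torsion and $b^+(Z)\le2$.*

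*Proof.* Let $P$ be a cap and $X=Z\cup P$. The class $[\omega]$ vanishes on $Z$, so $b^+(P)>0$. Let $\mathfrak s$ and $\mathfrak s_P$ be the canonical spin$^c$ structures of $Z$ and $P$. Both pieces have relative invariants $\psi$ in reduced Floer homology, and
$$SW_X(\mathfrak t\cup\mathfrak s_P)=\langle\psi(Z,\mathfrak t),\psi(P,\mathfrak s_P)\rangle\pmod2.$$

Taubes [Ta] proved that the canonical structure of $X$ has invariant $\pm1$. He also proved that no other spin$^c$ structure with nonzero invariant has the same value of $c_1\cdot[\omega]$.

By the first statement, $\psi(Z,\mathfrak s)\ne0$. By conjugation symmetry, $\psi(Z,\bar{\mathfrak s})\neq0$. As the total rank is one, $\mathfrak s$ and $\bar{\mathfrak s}$ agree on $\partial Z$ and the two invariants coincide. So $SW_X(\bar{\mathfrak s}\cup\mathfrak s_P)$ is odd. Since $\omega$ is exact on $Z$, the second statement gives $\bar{\mathfrak s}=\mathfrak s$. In particular $c_1(Z)$ is torsion.

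The cobordism $Z\smallsetminus B^4$ therefore induces maps in $\mathrm{Pin}(2)$-monopole Floer homology. The generator of $\widehat{HM}(S^3)$ comes from $\widehat{HS}(S^3)$ and maps to $\psi(Z,\mathfrak s)\ne0$. So the map on $\widehat{HS}$ is nonzero.

When the reduced rank is one, $\widehat{HS}(\partial Z,\mathfrak s)\to\overline{HS}(\partial Z,\mathfrak s)$ is injective [L, Lemma 1]. Hence the map on $\overline{HS}$ is nonzero. That map vanishes for a cobordism with $b_1=0$ and $b^+\ge3$ [L, Proposition 1]. ∎

### 5.4 Proof of Theorem 4.3

Let $C=C(d_1,\dots,d_r)$. Choose a complete unimodular fan in $\mathbb R^2$ with $r$ rays, so that $\mathbb R^2=C(e_1,\dots,e_r)$. This cone has the filling $T^2\times D^2$, for which $t=\chi=q=0$ and $m=1$.

Put $d_i'=\min(d_i,e_i,-3)$ and $C'=C(d')$. Repeated use of Lemma 5.2 gives two fillings of $C'$,
$$W_1\supset W,\qquad W_0\supset T^2\times D^2.$$
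Each step raises $12t$, $\chi$ and $q$ by one, and preserves $m$. Lemma 5.1 therefore gives
$$m(W)-1=t(W)-\frac{q(C)}{12}.\tag{3}$$

Attach a Weinstein handle to $W_i$ along $K$, and call the result $Z_i$. These are Liouville fillings of $Y'$. They have $b_1=b_3=0$, since $\pi_1(Y')\to\pi_1(Z_i)$ is onto. Their intersection forms are nondegenerate, so $(\chi+\sigma)(Z_i)=1+2b^+(Z_i)$. By Lemma 5.1 and additivity,
$$2\bigl(m(W)-1\bigr)=b^+(Z_1)-b^+(Z_0).\tag{4}$$

The torus $T$ is a nonzero class of square zero in $Z_0$, so $b^+(Z_0)>0$. By Lemmas 5.3 and 5.4, both $b^+(Z_i)$ are at most 2. The right side of (4) is even. Hence, for every filling of every cone,
$$m(W)=\begin{cases}1&\text{if }b^+(Z_1)>0,\\0&\text{if }b^+(Z_1)=0.\end{cases}\tag{5}$$

The image of $\pi_1(T)$ in $\pi_1(W)$ is normal with cyclic quotient. Suppose this quotient is non-trivial. Then $W$ has a connected cover $\widetilde W$, of some finite degree $p\ge2$, which fills the $p$-fold cover $\widetilde C$ of $C$. We have
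$$t(\widetilde W)=p\,t(W),\qquad 12-q(\widetilde C)=p\,(12-q(C)).$$
So (3) gives $m(\widetilde W)=p\,m(W)$, and (5) forces $m(W)=0$.

*Case $[T]=0$.* By Poincaré duality, the class in $H^1(Y_C;\mathbb Q)$ pulled back from the base circle extends over $W$. So the cyclic quotient is infinite, and $m(W)=0$. By (5), $b^+(W)\le b^+(Z_1)=0$.

*Case $[T]\neq0$.* Now $T$ is a nonzero class of square zero in $Z_1$, so $m(W)=1$ by (5). It follows that $\pi_1(T)\to\pi_1(W)$ is onto, and (3) gives $12\,t(W)=q(C)$. The image of $H_2(W)$ in $H_2(Z_1)$ is orthogonal to $T$, so $b^+(W)\le b^+(Z_1)-1\le1$.

By Lemma 5.4 both $c_1(Z_i)$ are torsion. After gluing the same cap, the two closed manifolds therefore have equal $c_1^2=2\chi+3\sigma$. They also have equal $\chi+\sigma$, by (4). Thus $\chi(W_1)=\chi(W_0)=q(C')$, and so $\chi(W)=q(C)$.

Finally $b_1(W)\le2$, $b_2(W)\ge1$ and $b_3(W)=0$, which gives $\chi(W)\ge0$. ∎

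### 5.5 Proof of the vanishing lemma

*Proof of Lemma 4.4.* On the collar take a compatible almost complex structure $J$ invariant under translations of the fibers. Take invariant horizontal lifts $e_0,e_3$ of the normal and tangential coordinate fields of the annulus, such that $e_1=Je_0$ and $e_2=Je_3$ are vertical.

Give $Y=\partial W$ the metric for which $se_1,se_2,e_3$ are orthonormal, with $s$ large. Extend it to a metric on $W$ which is a product near $Y$. We have $[e_1,e_2]=0$, and $[e_3,e_1]$, $[e_3,e_2]$ are vertical. So the Levi-Civita connection has coefficients independent of $s$ in this orthonormal frame.

The frame trivializes the spinor bundle $S=S^+\oplus S^-$ and the canonical bundle $\mathcal K$ near $Y$. Let $E$ be a Hermitian bundle trivialized near $Y$, with connection coefficients bounded there independently of $s$. The Dirac operator twisted by $E\otimes\alpha$ has boundary operator
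$$sB_{\rm fiber}+c(e_3)\nabla_{e_3}+R_s.$$
Here $B_{\rm fiber}$ is the flat Dirac operator along the tori twisted by $\alpha$, and $R_s$ is a uniformly bounded endomorphism.

The operator $B_{\rm fiber}$ is invertible. By the estimate in the proof of [FFY, Lemma 5.2], the boundary operator has a spectral gap growing linearly in $s$. Hence for large $s$ the Atiyah–Patodi–Singer index does not depend on $R_s$. By [FFY, Definition 5.5] it equals $RR(W,E\otimes\alpha)$.

Take $E=(S^+)^*\cong\mathbb C\oplus\mathcal K$. The twisted operator is then the usual one,
$$\Omega^0(\alpha)\oplus\Omega^+(\alpha)\longrightarrow\Omega^1(\alpha).$$
Since $H^*(Y;\alpha)=0$, its index is $(b^0-b^1+b^+)(W;\alpha)$ by [APS]. Here $b^0=0$. Also $b^1=0$, because $H^1(W;\alpha)$ injects into $H^1(Y;\alpha)$. Thus
$$RR(W,\alpha)+RR(W,\mathcal K\otimes\alpha)=b^+(W;\alpha).$$

To compare the two summands, choose a connection on $\mathcal K$ which is trivial near $Y$. The two boundary operators then coincide. The index densities differ by the degree four part of $(e^{c_1/2}-e^{-c_1/2})\hat A$, which is zero. So the summands are equal. ∎

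## 6 Examples

**Example 6.1 (Lagrangian skeleta).** Let $W$ be any Weinstein domain with boundary $Y_C$. In its completion the complement of the skeleton is $X_C$. Sending the skeleton to the apex makes it a conical fiber. The Milnor fibers of cusp singularities are examples; see [Ka] for their contact boundaries. Their monodromy is hyperbolic, unlike that of nodal fibers or Kodaira fibers.

**Example 6.2 (a Bohr–Sommerfeld fiber of multiplicity zero).** Let $C=C(-2,\dots,-2)$ with $r$ entries. We may take $u_i=(1,i)$. Then $Y_C$ is the circle bundle of Euler number $-r$ over a torus, with its prequantization contact structure.

The corresponding disk bundle has a Stein structure with this boundary [BO]. Its skeleton is a conical fiber, which is Bohr–Sommerfeld for $d-2\pi\sqrt{-1}\lambda$. A regular fiber is the circle bundle over a loop, and so bounds a solid torus. The skeleton is therefore exceptional, and its local Riemann–Roch number is zero.

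**Example 6.3 (no polyhedral polarization).** The twistor space of a closed oriented hyperbolic 4-manifold is symplectic with $c_1=0$, and $[\omega]$ is a positive multiple of the vertical Euler class $h$ [FP]. Rationally $p_1=h^2$, so $\int c_2\,h=-\frac12\int h^3<0$. By Theorem 2.3 it has no polyhedral polarization.

## 7 Comments

1. *Codimension four.* We do not know whether the difference in Theorem 2.3 vanishes for all $n$. The next coefficient calls for an analogue of Theorem 4.3 in dimension eight, where the gauge theory of Section 5.3 is not available.
2. *The hypotheses on the base.* Definition 2.1 assumes a straight discriminant with integral vertices, together with Condition 4. We do not prove that a given Calabi–Yau manifold has such a fibration.
3. *Codimension one.* Elliptic and hyperbolic singularities lie over hypersurfaces of the base and are not treated here.

## A Real analytic systems

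**Proposition A.1.** *Let $f$ be a proper real analytic integrable system on a real analytic symplectic 4-manifold. Suppose that $0\in\mathbb R^2$ is an isolated critical value, that the nearby fibers are nonempty and connected, and that $F=f^{-1}(0)$ is isotropic. Then $F$ is conical.*

*Proof.* The set $F$ has dimension at most 2, and a neighborhood deformation retracts onto it. Since $F$ is isotropic, $\omega$ has a primitive $\lambda$ there whose periods on $F$ vanish.

Cut a small punctured disk along a radius, obtaining a sector $S$. The periods of $\lambda$ define a local diffeomorphism $x:S\to\mathbb R^2$. By Hardt's triviality theorem the cycles can be chosen in finitely many subanalytic families. So $x$ is definable in the o-minimal structure $\mathbb R_{\rm an,exp}$ by [CM].

Along a definable arc tending to $0$, the cycles converge to cycles in $F$. By curve selection, $x$ tends to $0$ at the puncture. The set $x^{-1}(0)$ is discrete and definable, hence finite, and we shrink $S$ to make it empty.

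Lift $x$ to polar coordinates $(\rho,\theta)\in\mathbb R_{>0}\times\mathbb R$. The lifted monodromy $\tilde A$ maps the image of one edge of $S$ to that of the other. On each edge, near the puncture, $\rho$ is strictly monotone and $\theta$ is monotone and bounded. The function $\theta$ is strictly monotone along the level curves of $\rho$. So each small level set of $\rho$ is a single arc from one edge to the other, with different values of $\theta$ at its ends.

It follows that $\tilde A$ is not the identity, and that an edge does not run along a ray preserved by $\tilde A$. The fixed points of $\tilde A$ on the $\theta$-line form a discrete set. Thus near the puncture $\theta$ is bounded and takes values in one component $J$ of the complement of this set. The quotient $(\mathbb R_{>0}\times J)/\tilde A$ is $C^*$ for a cone $C$.

The map $x$ descends to a local isomorphism from a punctured disk to $C^*$, bijective on $\pi_1$. It tends to the apex at the puncture. For $J=\mathbb R$ this is clear. For bounded $J$, use the invariant function $|\xi_1\xi_2|$, where $\xi_1,\xi_2$ are linear forms vanishing on the two boundary rays. So near the puncture the map is a covering of degree one, as required. ∎
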